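# IRREDUCIBLE SUBFACTORS WITH INFINITE DEPTH AND INDEX BELOW 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the standard invariants of irreducible, infinite depth subfactors with Jones index between $4$ and $6$. They are the Temperley–Lieb–Jones invariants and, at index $3+\sqrt5$, the Fuss–Catalan invariants. None of them has property T. This answers a question of Bisch and Popa and shows that their example of index $6$ is optimal. The main step is a criterion for finite depth that involves only the first branch point of the principal graphs.

## 0. Introduction

Bisch and Popa proved in [BP] that the standard invariant of a group type inclusion $M^H\subset M\rtimes K$ has property T precisely when the group generated by $H$ and $K$ does. Taking a suitable quotient of $\mathbb Z_2*\mathbb Z_3$, they obtained an irreducible, infinite depth subfactor of index $6$ with property T standard invariant. They asked whether there is such a subfactor of smaller index [BP, problem a)]. The later examples coming from $SU_q(3)$ ([Ar], [PV]) have index greater than $9$.

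Lower bounds have come from the classification of small index subfactors. It was begun by Haagerup [Ha] and has reached index $5$ [JMS] and then $5\frac14$ [AMP]. It proceeds by enumerating candidate principal graphs, in its later stages by computer, and eliminating the surviving infinite families one at a time. Beyond $5\frac14$ the subfactors that are not $2$-supertransitive are understood up to index $6\frac15$ [LMP], but the $2$-supertransitive ones have remained out of reach. We settle the question without enumerating graphs.

**Theorem A.** *Let $N\subset M$ be an irreducible inclusion of II$_1$ factors with infinite depth and $4<[M:N]\le 6\frac15$. Then one of the following holds.*

i) *The standard invariant is Temperley–Lieb–Jones.*

ii) *The index is $3+\sqrt5$ and the standard invariant is the Fuss–Catalan invariant $A_3*A_4$ or its dual.*

iii) *The index is $6$ and $N\subset M$ has a nontrivial intermediate subfactor.*

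*In particular, $6$ is the smallest index of an irreducible, infinite depth subfactor whose standard invariant has property T.*

Theorem A is obtained by combining the known results on subfactors that are not $2$-supertransitive with the next theorem, whose proof uses no classification result.

**Theorem B.** *Let $N\subset M$ be $2$-supertransitive, with $4\le [M:N]\le 6\frac15$. Then either its standard invariant is Temperley–Lieb–Jones or it has finite depth. In the latter case the depth is less than $402\,n$, where $n$ is the supertransitivity.*

The paper is arranged as follows. Section 1 sets up notation and states the results we quote. Section 2 contains the criterion for finite depth, which is valid at every index $\geq 4$. The idea is that a low weight vector turns a path of length $n$ in the principal graph into a vector made of paths of length $n+2$. An extra step up at the end of the path and an extra step down at its beginning are orthogonal possibilities. This bounds their total weight, and the bound cannot hold all along an infinite ray. In section 3 we verify the criterion up to index $6\frac15$, prove theorems A and B, and list some consequences and problems.

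Low weight vectors and their annular consequences are used here as in Jones' work [Jo2]. Lemma 3.1 is a variant of Ocneanu's triple point obstruction (see [Ha]), whose relation to the rotation was found in [Jo2], [Sn] and [Pe]. The closest earlier criteria for finite depth are Popa's stability theorem [Po2] and its extension in [BiPe]. These require information about the principal graphs beyond the first branch point.

## 1. Principal graphs and property T

Throughout, $N\subset M$ is an irreducible inclusion of II$_1$ factors and $\delta=[M:N]^{1/2}$ satisfies $2\le\delta<\infty$. Let $X={}_NL^2(M)_M$. We write $X_+^k=X\otimes\bar X\otimes\cdots$ and $X_-^k=\bar X\otimes X\otimes\cdots$ for the alternating products of length $k$, and we omit the sign when it is determined by the context.

We use the usual graphical calculus. The spherical trace is denoted by $\mathrm{Tr}$, and $d(Z)=\mathrm{Tr}(1_Z)$. The cups $\cup:1\to X^2$ satisfy $\cup^*\cup=\delta$ and the zigzag identities. If $u$ is an irreducible bimodule and $p\in\mathrm{End}(u\otimes X^1)$, then

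$$(1\otimes\cup^*)(p\otimes1)(1\otimes\cup)=\frac{\mathrm{Tr}(p)}{d(u)}\,1_u. \tag{1.1}$$

Put $[0]=0$, $[1]=1$ and $[k+1]=\delta[k]-[k-1]$. The Jones–Wenzl projection $f_k\in\mathrm{End}(X^k)$ has trace $[k+1]$. It is killed by all caps, and $1-f_k$ is a linear combination of morphisms that factor through $X^{k-2}$. We also write $f_k$ for its range.

**Definition 1.1.** The subfactor is *$n$-supertransitive* if $f_1,\dots,f_n$ are irreducible. Its *supertransitivity* is the largest such $n$.

An equivalent condition is that $\mathrm{End}(X^n)$ is the Temperley–Lieb algebra. The condition does not depend on the sign, because $\mathrm{End}(X^n_+)$ and $\mathrm{End}(X^n_-)$ have the same dimension. The standard invariant is Temperley–Lieb–Jones (TLJ) exactly when the supertransitivity is infinite.

The vertices of the principal graph are the irreducible summands $u$ of the bimodules $X_+^k$. The *depth* $h(u)$ is the least such $k$. Every irreducible summand of $u\otimes X^1$ has depth $h(u)\pm1$. Let $u^{\uparrow}$ and $u^{\downarrow}$ be the parts of $u\otimes X^1$ of depth $h(u)+1$ and $h(u)-1$, and set

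$$o(u)=\frac{d(u^\uparrow)}{d(u)},\qquad r(u)=\frac{d(u^\downarrow)}{d(u)}.$$

Then

$$o(u)+r(u)=\delta. \tag{1.2}$$

We quote two classification theorems. They are needed only for subfactors that are not $2$-supertransitive.

**Theorem 1.2** ([AMP], which includes [JMS] and [Li]). *If $N\subset M$ has infinite depth and $4<[M:N]\le5\frac14$, then its standard invariant is TLJ, or is the Fuss–Catalan invariant $A_3*A_4$ of [BJ] or its dual, at index $3+\sqrt5$.*

**Theorem 1.3** [LMP]. *Suppose that $N\subset M$ is not $2$-supertransitive, has no nontrivial intermediate subfactor, and satisfies $3+\sqrt5<[M:N]\le6\frac15$. Then its standard invariant is one of three finite depth invariants of index $3+2\sqrt2$.*

Property T for standard invariants was introduced in [Po3]. By [PV] it is equivalent to the following condition on the category of bimodules: every net of completely positive multipliers that converges to $1$ pointwise converges uniformly. The *Haagerup property* means that some such net consists of multipliers vanishing at infinity. An infinite depth standard invariant therefore cannot have both properties.

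**Theorem 1.4** ([PV], building on [DFY]). *Amenable standard invariants, TLJ invariants and Fuss–Catalan invariants have the Haagerup property.*

## 2. A criterion for finite depth

In this section $N\subset M$ has finite supertransitivity $n\ge1$. Put

$$a=[n],\qquad b=[n+1],\qquad c=[n+2],\qquad \tau=\frac ac,\qquad \eta=\frac1b .$$

Thus $\delta=\frac cb(1+\tau)$ and $\tau<1$. Write $f=f_{n+1}$, and let

$$\mathcal A_\pm=f\,\mathrm{End}(X_\pm^{n+1})\,f,\qquad \mathrm{tr}=c^{-1}\mathrm{Tr}.$$

These algebras have the same dimension $m\ge2$ (see lemma 2.2).

Fix a sign and decompose $f=\bigoplus_V m_VV$ into irreducibles. Set

$$s_V=\frac{d(V)}{m_Vc}.$$

Listing each $s_V$ exactly $m_V^2$ times, we get $m$ positive numbers $s_1,\dots,s_m$ with sum $1$. We call them the *weights* of $\mathcal A_\pm$. If $\mathcal A_\pm$ is abelian, they are the normalized traces of its minimal projections. Define

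$$\Delta_\pm=\frac14\Big(\sum_{i=1}^m\frac1{s_i}-m^2\Big),\qquad A_\pm=m-1+\Delta_\pm .$$

Note that $\Delta_\pm\geq0$. If $n$ is even, conjugation gives a trace preserving anti-isomorphism between $\mathcal A_+$ and $\mathcal A_-$, so the two lists of weights coincide. Finally, put

$$D=\Delta_++\Delta_-,\qquad E=2\sqrt{\Delta_+\Delta_-},$$

$$G=(m-1)\tau-\frac{1-\tau}{2}\,D-\frac{\eta^2D+\eta E}{1-\eta^2}. \tag{2.1}$$

The goal of this section is the following theorem.

**Theorem 2.1.** *If $G>0$, then $N\subset M$ has finite depth, and its depth is less than*

$$\Big(2+\frac{2\max A_\pm}{G}\Big)\,n .$$

It will be deduced from proposition 2.4. We begin with two lemmas.

Fix a sign $\epsilon$ and write $\mathcal A=\mathcal A_\epsilon$ and $\mathcal A'=\mathcal A_{-\epsilon}$. Both carry the inner product given by $\mathrm{tr}$. Let $\mathcal H$ be the space of morphisms $\xi:X^n_\epsilon\to X_\epsilon^{n+2}$ with $\xi f_n=\xi$, with inner product $(\xi,\zeta)=c^{-1}\mathrm{Tr}(\zeta^*\xi)$. Since $f_n$ is irreducible,

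$$\zeta^*\xi=\frac cb\,(\xi,\zeta)\,f_n . \tag{2.2}$$

Define $R:\mathcal A\to\mathcal H$ and $L:\mathcal A'\to\mathcal H$ by

$$R(y)=(y\otimes1)(f_n\otimes\cup),\qquad L(y')=(1\otimes y')(\cup\otimes f_n).$$

Both maps are isometries.

**Lemma 2.2.**

i) *There is a unitary map $S\mapsto S'$ from the trace zero part of $\mathcal A$ onto the trace zero part of $\mathcal A'$ such that $R(S)=L(S')$.*

ii) *With $\theta=(-1)^n\eta$, we have*

$$(f\otimes1)L(f)=\theta R(f),\qquad (1\otimes f)R(f)=\theta L(f),\qquad (R(f),L(f))=\theta .$$

*Proof.* i) The left and right partial traces of $y\in\mathcal A$ are supported under $f_n$. As $f_n$ is irreducible, both are equal to $b^{-1}\mathrm{Tr}(y)f_n$. Hence the trace zero elements of $\mathcal A$ are exactly the elements of $\mathrm{End}(X_\epsilon^{n+1})$ that are killed by capping any two cyclically adjacent strings. The same holds for $\mathcal A'$. This condition and the inner product are preserved by the rotation

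$$S'=(\cup^*\otimes1)(1\otimes S\otimes1)(1\otimes\cup).$$

The zigzag identity gives $L(S')=R(S)$.

ii) For $0\le i\le n$, let $\cup_i\in\mathcal H$ be $f_n$ followed by the insertion of a cup after the $i$-th string. Consider

$$\zeta=\sum_{i=0}^n(-1)^i\,\frac{[n+1-i]}{[n+1]}\,\cup_i .$$

The recursion for $[k]$ shows that $\zeta$ is killed by every cap on the last $n+1$ strings. So $\zeta=(1\otimes f)\zeta$. Since $1\otimes f$ kills $\cup_1,\dots,\cup_n$, we get $\zeta=L(f)$. Since $f\otimes 1$ kills $\cup_0,\dots,\cup_{n-1}$, we get $(f\otimes1)L(f)=\theta R(f)$. The second formula is the mirror image of the first. The third follows by pairing the first with $R(f)$. $\square$

**Lemma 2.3.** *Let $S_1,\dots,S_{m-1}$ be an orthonormal basis of the trace zero part of $\mathcal A_\epsilon$. There are scalars $\alpha_j$ such that*

$$\sum_j|\alpha_j|^2=\Delta_\epsilon,\qquad \sum_j(S_j+\alpha_jf)^*(S_j+\alpha_jf)=A_\epsilon f .$$

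*Proof.* Let $z_V$ be the minimal central projections of $\mathcal A_\epsilon$, and put $z=\sum_Vs_V^{-1}z_V$. For an orthonormal basis $(e_i)$ of $\mathcal A_\epsilon$, the element $\sum_ie_i^*e_i$ does not depend on the basis. Computing it with normalized matrix units gives $z$. Therefore $\sum_jS_j^*S_j=z-f$. Moreover $\mathrm{tr}(z)=m$ and $\mathrm{tr}(z^2)=\sum_i1/s_i$.

Take $\alpha_j=-\frac12\mathrm{tr}(S_jz)$. Then $\sum_j\bar\alpha_jS_j=-\frac12(z-mf)$. This element is selfadjoint, and its squared norm is $\Delta_\epsilon$. Hence $\sum_j|\alpha_j|^2=\Delta_\epsilon$, and the sum in the statement equals

$$(z-f)-(z-mf)+\Delta_\epsilon f=A_\epsilon f. \qquad\square$$

The next proposition is the heart of the argument. Put

$$B=\frac cb\Big(m-1+\frac{D+\eta E}{1-\eta^2}\Big).$$

**Proposition 2.4.** *Let $u$ be a vertex of the principal graph and let $\epsilon=(-1)^{h(u)}$. Let $v$ be an irreducible summand of $u\otimes X^n_\epsilon$ with $h(v)=h(u)+n$. Then*

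$$A_\epsilon\,o(v)+A_{-\epsilon}\,r(u)\le B .$$

*Proof.* We first construct test vectors in $\mathcal H$. Choose $S_j$ and $\alpha_j$ as in lemma 2.3. The rotated elements $S_j'$ form an orthonormal basis of the trace zero part of $\mathcal A'$. Let $\beta_j$ be the scalars that lemma 2.3 provides for this basis. Put

$$y_j=S_j+\alpha_jf,\qquad y_j'=S_j'+\beta_jf,$$

$$\xi_j=R(S_j)+\alpha_j\,\frac{R(f)-\theta L(f)}{1-\eta^2}+\beta_j\,\frac{L(f)-\theta R(f)}{1-\eta^2}.$$

By lemma 2.2,

$$(f\otimes1)\xi_j=R(y_j),\qquad(1\otimes f)\xi_j=L(y_j'). \tag{2.3}$$

The unit vector $R(S_j)=L(S_j')$ is orthogonal to both $R(f)$ and $L(f)$. Consequently

$$\|\xi_j\|^2\le1+\frac{|\alpha_j|^2+|\beta_j|^2+2\eta|\alpha_j||\beta_j|}{1-\eta^2}.$$

Summing over $j$ and using the Cauchy–Schwarz inequality, we obtain $\frac cb\sum_j\|\xi_j\|^2\le B$.

Now choose an isometry $\gamma:v\to u\otimes X^n$. All irreducible summands of $u\otimes X^{n-2}$ have depth less than $h(v)$, so $(1\otimes f_n)\gamma=\gamma$. Define

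$$\Xi_j=(1_u\otimes\xi_j)\gamma:\ v\to u\otimes X^{n+2}.$$

Endomorphisms of $v$ are scalars, and (2.2) gives

$$\sum_j\Xi_j^*\Xi_j\le B. \tag{2.4}$$

Let $p$ be the central projection of $\mathrm{End}(u\otimes X^{n+1})$ onto the summands of depth $h(u)+n+1$. Let $p'\in\mathrm{End}(u\otimes X^1)$ be the projection onto $u^\downarrow$. The summands of $u^\downarrow\otimes X^n$ have depth at most $h(u)+n-1$. Hence $p\otimes1$ and $p'\otimes1$ are *orthogonal* projections in $\mathrm{End}(u\otimes X^{n+2})$. We compute the contribution of each of them to (2.4).

For reasons of depth, $p=p(1\otimes f)$. By (2.3),

$$(p\otimes1)\Xi_j=\big(p(1\otimes y_j)\otimes1\big)(\gamma\otimes\cup).$$

Since $p$ is central and $\sum_jy_j^*y_j=A_\epsilon f$, it follows that

$$\sum_j\Xi_j^*(p\otimes1)\Xi_j=A_\epsilon\,(\gamma^*\otimes\cup^*)(p\otimes1)(\gamma\otimes\cup).$$

The operator $(\gamma^*\otimes1)p(\gamma\otimes1)$ is the projection of $v\otimes X^1$ onto $v^\uparrow$. By (1.1), the right side therefore equals $A_\epsilon\,o(v)$.

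Next, $v$ does not occur in $u^\downarrow\otimes X^{n-1}$. So every morphism $v\to u^\downarrow\otimes X^{n+1}$ is fixed by $1\otimes f$. This applies to $(p'\otimes1)\Xi_j$ and also to

$$\Xi=(p'\otimes1)(1_u\otimes\cup\otimes1)\gamma .$$

By (2.3) we have $(p'\otimes1)\Xi_j=(1\otimes y_j')\Xi$. Using $\sum_jy_j'^*y_j'=A_{-\epsilon}f$ and then (1.1), we find

$$\sum_j\Xi_j^*(p'\otimes1)\Xi_j=A_{-\epsilon}\,\Xi^*\Xi=A_{-\epsilon}\,r(u).$$

The two projections are orthogonal, so the sum of the two contributions is at most $B$ by (2.4). $\square$

*Proof of theorem 2.1.* Suppose that the principal graph has a vertex of depth $2ln$, with $l\geq 1$. On a shortest path from the initial vertex to it, let $v_j$ be the vertex of depth $jn$, for $0\le j\le 2l$. Proposition 2.4 applies to each pair $(v_j,v_{j+1})$. With $\epsilon_j=(-1)^{jn}$ it gives

$$A_{\epsilon_j}\,o(v_{j+1})+A_{-\epsilon_j}\,r(v_j)\le B,\qquad 0\le j<2l .$$

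Add these inequalities. For $0<j<2l$, the coefficients of $o(v_j)$ and $r(v_j)$ are $A_{\epsilon_{j-1}}$ and $A_{-\epsilon_j}$. They are equal: if $n$ is odd then $\epsilon_{j-1}=-\epsilon_j$, and if $n$ is even then $A_+=A_-$. We may thus apply (1.2) at each of these vertices. After discarding the two nonnegative end terms, we get

$$l(A_++A_-)\delta-\delta\max A_\pm\le2lB .$$

From $\delta=\frac cb(1+\tau)$ and (2.1) one computes

$$(A_++A_-)\delta-2B=\frac{2c}{b}\,G .$$

Hence $2lG\le(1+\tau)\max A_\pm\le 2\max A_\pm$. So $l$ is bounded, and taking $l$ maximal gives the stated bound on the depth. $\square$

**Remark 2.5.** The strict inequality $G>0$ is necessary in theorem 2.1. The index $4$ subfactor with principal graph $D_\infty$ has $n=1$, $\tau=\frac13$, $\eta=\frac12$, and weights $\frac13,\frac23$ for both signs. This gives $\Delta_\pm=\frac18$ and $G=0$.

## 3. Subfactors with index at most $6\frac15$

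To apply theorem 2.1 we must show that the weights cannot be too uneven. We keep the notation of section 2.

**Lemma 3.1.**

i) *Every weight is at least $\dfrac b{\delta c}$.*

ii) *Suppose that $m=2$, and let $\rho_\pm\ge1$ be the ratio of the two weights of $\mathcal A_\pm$. Then*

$$\Delta_\pm=\frac{(\rho_\pm-1)^2}{4\rho_\pm},\qquad \sqrt{\rho_+\rho_-}\le\frac{c+1}b .$$

iii) *Suppose that $m=3$, and let $t_\pm$ be the largest weight of $\mathcal A_\pm$. Then*

$$t_++t_-\le\max\Big(1,\ 2-\frac{2b}c\Big).$$

*Proof.* i) The bimodule $V$ occurs at least $m_V$ times in $f_n\otimes X^1$. By Frobenius reciprocity, $f_n$ occurs at least $m_V$ times in $V\otimes X^1$. Hence $\delta\, d(V)\ge m_Vb$.

In cases ii) and iii) both algebras are abelian. For minimal projections $Q\in\mathcal A$ and $Q'\in\mathcal A'$ with normalized traces $s$ and $s'$, put

$$U(Q,Q')=\frac{(R(Q),L(Q'))}{\sqrt{ss'}} .$$

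By (2.2), $R(Q)$ and $L(Q')$ are multiples of partial isometries with initial projection $f_n$. Their final projections $e$ and $e'$ satisfy $e\le Q\otimes1$ and $e'\le1\otimes Q'$. Therefore

$$b\,|U(Q,Q')|^2=\mathrm{Tr}(ee')\le\mathrm{Tr}\big((Q\otimes1)(1\otimes Q')\big)=\frac{\mathrm{Tr}(Q)\mathrm{Tr}(Q')}{b}.$$

The last equality follows by taking the left partial trace of $Q$ and the right partial trace of $Q'$. Thus

$$|U(Q,Q')|\le\frac cb\sqrt{ss'}. \tag{3.1}$$

ii) The formula for $\Delta_\pm$ is immediate. Let $Q$ and $Q'$ have the smaller weights. The trace zero parts are one-dimensional, so we can write

$$Q=sf+\sqrt{s(1-s)}\,S,\qquad Q'=s'f+\omega\sqrt{s'(1-s')}\,S',$$

where $S$ is a unit vector of trace zero and $|\omega|=1$. Lemma 2.2 gives

$$|U(Q,Q')|\ge\sqrt{(1-s)(1-s')}-\eta\sqrt{ss'} .$$

Combine this with (3.1) and divide by $\sqrt{ss'}$.

iii) By lemma 2.2, the orthogonal projection of $R(y)$ onto $L(\mathcal A')$ has squared norm $\mathrm{tr}(y^*y)-(1-\eta^2)|\mathrm{tr}(y)|^2$. Hence, in the $3\times3$ matrix $(|U(Q,Q')|^2)$, the row belonging to a weight $s$ has sum $1-(1-\eta^2)s$. The same is true for the columns.

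Consider the two rows that do not belong to the largest weight $t_+$. Their entries add up to $2-(1-\eta^2)(1-t_+)$. Bound the entries in the column of $t_-$ by the sum of that column, and the other four entries by (3.1). After rearranging, this gives

$$1+(1-\eta^2)(t_++t_--1)\le\frac{c^2}{b^2}(1-t_+)(1-t_-).$$

If $t_++t_-\ge1$, it follows that

$$\frac{b^2}{c^2}\le(1-t_+)(1-t_-)\le\Big(1-\frac{t_++t_-}{2}\Big)^2,$$

which is the claim. $\square$

**Proposition 3.2.** *If $n\ge2$ and $4\le\delta^2\le6\frac15$, then $G>0$ and $\max A_\pm\le200\,G$.*

*Proof.* The ratios $x_k=[k]/[k+1]$ satisfy $x_{k+1}=1/(\delta-x_k)$ and $x_0=0$. So they increase with $k$ and decrease with $\delta$. It follows that $\tau$, $b/c$ and $b/(\delta c)$ are smallest when $n$ is smallest and $\delta^2=6.2$. At that value, $[3]=5.2$, $[4]=4.2\,\delta$ and $[5]=20.84$.

Similarly, $(c+1)/b=\delta-x_n+\eta$ decreases with $n$. It equals $\delta-\frac1{\delta+1}$ for $n=2$ and $\delta-\frac1\delta$ for $n=3$. With lemma 3.1 i) we obtain the following bounds.

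| | $\tau\ge$ | $b/c\ge$ | weights $\ge$ | $(c+1)/b\le$ |
|---|---|---|---|---|
| $n\ge2$ | $0.238$ | $0.497$ | $0.199$ | $2.204$ |
| $n\ge3$ | $0.2495$ | $0.501$ | $0.2015$ | $2.0885$ |

In particular $m\le5$. Next,

$$\frac{\eta}{1-\eta}=\frac1{b-1}\le\frac1{\delta^2-2}=\frac{[2]}{[4]}\le\tau .$$

Since $E\le D$, formula (2.1) gives

$$G\ge(m-1)\tau-D\Big(\frac{1-\tau}2+\frac\eta{1-\eta}\Big)\ge(m-1)\tau-\frac D2(1+\tau). \tag{3.2}$$

We will use repeatedly that $\sum_i1/s_i$ can only increase when the list of weights is replaced by a list that majorizes it.

*Case 1: $m=4$ or $m=5$.* If $m=4$, the weights are majorized by $(0.403,\,0.199,\,0.199,\,0.199)$, so $\Delta_\pm\le0.39$. If $m=5$, then $\Delta_\pm\le\frac14(5/0.199-25)<0.04$. In both cases (3.2) gives $G\ge0.2$, while $A_\pm\le4.1$.

*Case 2: $n$ is even and $m=2$ or $m=3$.* Here the two lists of weights coincide.

If $m=2$, lemma 3.1 ii) gives $\rho_\pm\le2.204$, so $\Delta_\pm\le0.165$. By (3.2), $G\ge0.835\,\tau-0.165>0.03$.

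If $m=3$, lemma 3.1 iii) gives $t_\pm\le0.503$. The weights are then majorized by $(0.503,\,0.298,\,0.199)$, so $\Delta_\pm\le0.343$. By (3.2), $G\ge1.657\,\tau-0.343>0.05$.

In both cases $A_\pm\le2.4$.

In the remaining two cases $n$ is odd, so $n\ge3$. We may use the second row of the table, and we have

$$\eta\le\frac1{[4]}=\frac1{\delta(\delta^2-2)}\le\min\Big(\frac14,\ \frac\tau2\Big). \tag{3.3}$$

*Case 3: $n$ is odd and $m=3$.* Put $\sigma=0.2015$ and $t=\max(t_+,t_-,\frac12)$. Then $\frac12\le t\le1-2\sigma=0.597$. By lemma 3.1 iii), $t_++t_-\le1$. So one list of weights is majorized by $(t,\,1-\sigma-t,\,\sigma)$ and the other by $(1-t,\,t-\sigma,\,\sigma)$. Hence

$$4D+18\le\frac1t+\frac1{1-t}+\frac1{1-\sigma-t}+\frac1{t-\sigma}+\frac2\sigma .$$

The right side is convex in $t$ and symmetric about $\frac12$. Its maximum is therefore attained at $t=0.597$, where it is less than $21.574$. Thus $D\le0.894$ and $A_\pm\le2.894$.

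By (3.3), $\eta/(1-\eta)\le\frac23\tau$. The first inequality in (3.2) now gives

$$G\ge2\tau-0.447\Big(1+\frac\tau3\Big)=1.851\,\tau-0.447>0.0148 .$$

*Case 4: $n$ is odd and $m=2$.* Write $\rho_\pm=e^{2w_\pm}$, so that $\sqrt{\Delta_\pm}=\sinh w_\pm$. Both weights are at least $0.2015$, so $\rho_\pm\le3.963$ and $\sqrt{\Delta_\pm}\le0.745$. Lemma 3.1 ii) gives $e^{w_++w_-}\le2.0885$, and therefore

$$\sqrt{\Delta_+}+\sqrt{\Delta_-}\le\sinh(w_++w_-)\le0.805 .$$

It follows that

$$D+E\le0.65,\qquad D\le0.745^2+0.06^2\le0.56 .$$

In particular $A_\pm\le1.56$. By (3.3),

$$\frac{\eta^2D+\eta E}{1-\eta^2}\le\frac{8\tau}{15}\Big(\frac D4+0.65-D\Big).$$

Substituting this in (2.1) and using $\tau\ge0.2495$, we get

$$G\ge\tau\,(0.653+0.9D)-\frac D2\ge0.1629-0.2755\,D>0.008 .$$

In each case $G>0$ and $\max A_\pm\le200\,G$. $\square$

*Proof of theorem B.* If the standard invariant is not TLJ, then the supertransitivity $n$ is finite and at least $2$. Apply proposition 3.2 and theorem 2.1. $\square$

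*Proof of theorem A.* If $N\subset M$ is $2$-supertransitive, theorem B gives i). So suppose that it is not. If $[M:N]\le5\frac14$, theorem 1.2 gives ii).

Assume now that $[M:N]>5\frac14$. Since the depth is infinite, theorem 1.3 shows that there is a nontrivial intermediate subfactor. The index is then a product of two Jones indices, both at least $2$. By [Jo1] the smallest such indices are

$$2,\qquad \frac{3+\sqrt5}2,\qquad 3,\qquad 4\cos^2\frac\pi7=3.24\ldots$$

The only product of two of them in $(5\frac14,6\frac15]$ is $2\cdot3=6$. This is iii).

The last assertion of theorem A is contained in the next corollary. $\square$

**Corollary 3.3.** *The standard invariant of every irreducible subfactor of index less than $6$ has the Haagerup property. It has property T only if the depth is finite. The smallest index of an irreducible, infinite depth subfactor with property T standard invariant is $6$.*

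*Proof.* Standard invariants of finite depth, and those of irreducible subfactors of index at most $4$, are amenable [Po1]. By alternatives i)–iii) of theorem A, all others of index less than $6$ are TLJ or Fuss–Catalan. Theorem 1.4 gives the Haagerup property, which excludes property T in infinite depth. The value $6$ is attained by [BP, corollary 2.9]. $\square$

Bisch and Popa also asked for irreducible, infinite depth examples with property T that have no intermediate subfactor or have noninteger index [BP, problems b) and c)]. Such examples were found in [Ar] and [PV]. Theorems A and 1.4 show that all of them must have index greater than $6\frac15$.

**Corollary 3.4.** *If $4<[M:N]\le6\frac15$ and $[M:N]$ is not a cyclotomic integer, then the standard invariant of the irreducible subfactor $N\subset M$ is TLJ.*

*Proof.* The index of a finite depth subfactor is a cyclotomic integer [ENO], and so are $3+\sqrt5$ and $6$. Apply theorem A. $\square$

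**Remark 3.5.**

i) Quotients of $\mathbb Z_2*\mathbb Z_3$ give uncountably many standard invariants of irreducible subfactors at index $6$ ([BH], see also [BNP]). By Ocneanu rigidity there are only countably many finite depth standard invariants (see [ENO], [JMS]). So theorem A shows that $6$ is the first index at which there are uncountably many standard invariants of irreducible subfactors.

ii) An extremal subfactor with index strictly between $4$ and $3+2\sqrt2$ is irreducible [PiPo]. In that range, corollary 3.3 therefore applies to all extremal subfactors.

We close with three problems that the above results leave open.

a) Is there a $2$-supertransitive subfactor of infinite depth and index less than $9$ whose standard invariant is not TLJ? The fundamental representations of $SU(3)$ and $SU_q(3)$ give examples at every index $\ge9$.

b) What is the infimum of the noninteger indices of irreducible, infinite depth subfactors with property T standard invariant? It lies between $6\frac15$ and $9$.

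c) Classify the finite depth subfactors with index in $(5\frac14,6\frac15]$. Theorem B leaves only finitely many possible principal graphs for each supertransitivity $n\ge2$.

## References

[AMP] N. Afzaly, K. Morrison, D. Penneys, *The classification of subfactors with index at most $5\frac14$*, Mem. Amer. Math. Soc. 284 (2023), arXiv:1509.00038.

[Ar] Y. Arano, *Unitary spherical representations of Drinfeld doubles*, J. Reine Angew. Math. 742 (2018).

[BiPe] S. Bigelow, D. Penneys, *Principal graph stability and the jellyfish algorithm*, Math. Ann. 358 (2014).

[BH] D. Bisch, U. Haagerup, *Composition of subfactors: new examples of infinite depth subfactors*, Ann. Sci. École Norm. Sup. 29 (1996).

[BJ] D. Bisch, V. F. R. Jones, *Algebras associated to intermediate subfactors*, Invent. Math. 128 (1997).

[BNP] D. Bisch, R. Nicoara, S. Popa, *Continuous families of hyperfinite subfactors with the same standard invariant*, Internat. J. Math. 18 (2007).

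[BP] D. Bisch, S. Popa, *Examples of subfactors with property T standard invariant*, Geom. Funct. Anal. 9 (1999).

[DFY] K. De Commer, A. Freslon, M. Yamashita, *CCAP for universal discrete quantum groups*, Comm. Math. Phys. 331 (2014).

[ENO] P. Etingof, D. Nikshych, V. Ostrik, *On fusion categories*, Ann. of Math. 162 (2005).

[Ha] U. Haagerup, *Principal graphs of subfactors in the index range $4<[M:N]<3+\sqrt2$*, in: Subfactors (Kyuzeso, 1993), World Scientific, 1994.

[Jo1] V. F. R. Jones, *Index for subfactors*, Invent. Math. 72 (1983).

[Jo2] V. F. R. Jones, *Quadratic tangles in planar algebras*, Duke Math. J. 161 (2012).

[JMS] V. F. R. Jones, S. Morrison, N. Snyder, *The classification of subfactors of index at most 5*, Bull. Amer. Math. Soc. 51 (2014).

[Li] Z. Liu, *Composed inclusions of $A_3$ and $A_4$ subfactors*, Adv. Math. 279 (2015).

[LMP] Z. Liu, S. Morrison, D. Penneys, *1-supertransitive subfactors with index at most $6\frac15$*, Comm. Math. Phys. 334 (2015).

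[Pe] D. Penneys, *Chirality and principal graph obstructions*, Adv. Math. 273 (2015).

[PiPo] M. Pimsner, S. Popa, *Entropy and index for subfactors*, Ann. Sci. École Norm. Sup. 19 (1986).

[Po1] S. Popa, *Classification of amenable subfactors of type II*, Acta Math. 172 (1994).

[Po2] S. Popa, *An axiomatization of the lattice of higher relative commutants of a subfactor*, Invent. Math. 120 (1995).

[Po3] S. Popa, *Some properties of the symmetric enveloping algebra of a subfactor, with applications to amenability and property T*, Doc. Math. 4 (1999).

[PV] S. Popa, S. Vaes, *Representation theory for subfactors, λ-lattices and C\*-tensor categories*, Comm. Math. Phys. 340 (2015).

[Sn] N. Snyder, *A rotational approach to triple point obstructions*, Anal. PDE 6 (2013).
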